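\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}

\begin{document}

\title{Type and cotype of symmetric operator spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Rademacher type and cotype of a symmetric Banach function or sequence space $E$ pass to the corresponding operator space with no loss in the exponent. The type constant increases by at most an absolute factor. The cotype $q$ constant of the operator ideal $S_E$ is equivalent, within absolute factors, to the $(q,2)$-concavity constant of $E.$ The proofs compare a sum of arbitrarily many operators with a sum of functions, at the cost of a dilation which does not depend on the number of summands. The same comparison shows that an $r$-normed symmetric function space generates an $r$-normable operator space.
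\end{abstract}

\maketitle

\section{Introduction}

In 1974, N. Tomczak-Jaegermann \cite{TJ74} proved that the Schatten ideal $S_s,$ $1\leq s<\infty,$ has the same Rademacher type and cotype as $l_s.$ Let $r_k$ be independent random signs and let $1<p\leq2\leq q<\infty.$ The type and cotype constants $T_p(X)$ and $C_q(X)$ of a Banach space $X$ are the least constants such that
$$\Big(\Ex\Big\|\sum_kr_kx_k\Big\|^2\Big)^{1/2}\leq T_p(X)\Big(\sum_k\|x_k\|^p\Big)^{1/p},$$
$$\Big(\sum_k\|x_k\|^q\Big)^{1/q}\leq C_q(X)\Big(\Ex\Big\|\sum_kr_kx_k\Big\|^2\Big)^{1/2}$$
for all finite sequences in $X.$ The space has type $p$ (cotype $q$) if the constant is finite.

Every symmetric Banach sequence space $E\subset c_0$ defines an ideal $S_E$ of compact operators, normed by $\|x\|_E=\|\mu(x)\|_E,$ where $\mu(x)$ is the sequence of singular values. If $E$ has finite dimension $N,$ this formula gives the general unitarily invariant norm on $N\times N$ matrices. In the same way, a symmetric function space $E$ defines a space $E(\M,\tau)$ of operators affiliated with a semifinite von Neumann algebra $\M.$ The following problem goes back to the work of Garling and Tomczak-Jaegermann \cite{GTJ}.

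\begin{quest}\label{q1} Suppose that $E$ has type $p$ (respectively, cotype $q$). Is the same true of $S_E$ and of $E(\M,\tau)?$
\end{quest}

For $S_E,$ the cases $p=2$ and $q=2$ were settled in \cite{GTJ}. The answer is also positive when $E$ is $p$-convex and $q$-concave, by results of Tomczak-Jaegermann \cite{TJ84} and Xu \cite{Xu} (see also \cite{DDS} and the survey \cite{CK}). For general $E,$ this approach loses an arbitrarily small amount in the exponent. For instance, the Lorentz space $L_{q,1},$ $q>2,$ has cotype $q$ but is not $q$-concave. Other lifting problems have since been solved, most recently the one for the UMD property by Huang and Sukochev \cite{HS}. To the best of our knowledge, Question \ref{q1} has remained open for $p<2$ and for $q>2.$

In finite dimensions only the constants matter, and the problem takes a sharper form.

\begin{quest}\label{q2} Is $T_p(S_E)$ bounded by an absolute multiple of $T_p(E)?$ Which invariant of $E$ determines $C_q(S_E)?$
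\end{quest}

We know of no earlier answer to the first part even for $p=2.$ The noncommutative Khintchine inequalities \cite{LMS,DR} bound $T_2(S_E)$ by the product of the $2$-convexity constant of $E$ and a Khintchine constant. The latter is not bounded uniformly in $E,$ as the example $E=l_\infty^N$ shows.

Our main theorem answers both questions. Denote by $K_q(E)$ the $(q,2)$-concavity constant of $E,$ that is, the least constant such that
$$\Big(\sum_k\|f_k\|_E^q\Big)^{1/q}\leq K_q(E)\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_E,\quad f_k\in E.$$

\begin{thm}\label{main} There is an absolute constant $c$ with the following property. Let $1<p\leq2\leq q<\infty$ and consider either of the following settings.
\begin{enumerate}
\item $E$ is a symmetric Banach function space on $(0,a),$ where $\tau(1)\leq a\leq\infty,$ and $\mathcal{E}=E(\M,\tau).$
\item $E$ is a symmetric Banach sequence space, of finite or infinite dimension, and $\mathcal{E}=S_E.$
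\end{enumerate}
Then the following assertions hold.
\begin{enumerate}[(i)]
\item $T_p(\mathcal{E})\leq c\,T_p(E).$
\item $C_q(\mathcal{E})\leq c\,K_q(E).$
\item If $E$ is an infinite-dimensional sequence space, then also $T_p(E)\leq T_p(S_E)$ and $K_q(E)\leq C_q(S_E).$
\end{enumerate}
\end{thm}

By classical theorems of Maurey, a Banach lattice $E$ has cotype $q$ if and only if $K_q(E)<\infty.$ Moreover, for $q>2$ one has $K_q(E)\leq c_qC_q(E),$ with $c_q$ depending only on $q$ (see \cite[Sections 1.d and 1.f]{LT2} and \cite[Chapters 10 and 16]{DJT}). This gives the following corollary.

\begin{cor} If $E$ has type $p$ (respectively, cotype $q$), then so does $\mathcal{E}.$ For $q>2,$ we have $C_q(\mathcal{E})\leq c\,c_qC_q(E).$
\end{cor}

Assertion (i) says that the type constants of any unitarily invariant matrix norm can be computed, up to an absolute factor, on diagonal matrices. For the operator norm, it recovers the bound $T_2(S_\infty^N)\leq c\sqrt{\log(N+1)}.$ We do not decide whether $K_2(E)$ is bounded by an absolute multiple of $C_2(E).$ By (ii) and (iii), this commutative question is equivalent to the corresponding one for $C_2(S_E).$

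We now describe the method and its sources. The starting point is the way in which Sukochev and Zanin \cite[Section 3]{SZ} lift symmetric functionals to traces. They use the inequalities
\begin{equation}\label{sz}
\mu(x+y)\lhd\mu(x)+\mu(y)\lhd2\sigma_{1/2}\mu(x+y),\quad x,y\geq0,
\end{equation}
where $\sigma_s$ is a dilation and $\lhd$ is the uniform submajorization of Kalton and Sukochev \cite{KS}. The idea is that a sum of operators is squeezed between sums of functions, so that noncommutativity costs only a dilation. With $n$ summands, the dilation factor in \eqref{sz} becomes $n.$ This is harmless for a trace, but is of no use for type and cotype.

We show that, if the functions $\mu(x_k)$ are suitably rearranged before they are added, then the dilation factor is absolute and both comparisons hold pointwise (Theorems \ref{upper} and \ref{lower}). The upper comparison also holds for sums with random signs (Theorem \ref{rademacher}). Two further devices resemble ones in \cite{SZ}: cutting at nodes which grow geometrically, and averaging over dilations. We then use the inequality of Ivanisvili, van Handel and Volberg \cite{IVV} to obtain (i), and a factorization due to Cadilhac \cite{Cad} to obtain (ii).

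Since the comparisons are pointwise, they do not require local convexity. Corollary \ref{rnorm} uses this to extend the Kalton--Sukochev theorem, in isomorphic form, from norms to $r$-norms.

Theorem \ref{main} is proved in Section \ref{proof}. The appendix contains two auxiliary lemmas which are essentially known.

\section{Definitions and preliminaries}

Let $\M$ be a von Neumann algebra with a faithful normal semifinite trace $\tau.$ All operators below are $\tau$-measurable. We set
$$d_x(\lambda)=\tau(\chi_{(\lambda,\infty)}(|x|)),\qquad\mu(t,x)=\inf\{\lambda\geq0:\ d_x(\lambda)\leq t\},$$
and use the same notation for functions. The measure of a set is denoted by $m.$ We write $x\prec\prec y$ if $\int_0^t\mu(x)\leq\int_0^t\mu(y)$ for all $t>0.$ The dilation is $(\sigma_sf)(t)=f(t/s).$ If $d_x(\alpha\lambda)\leq\beta d_y(\lambda)$ for all $\lambda>0,$ then $\mu(x)\leq\alpha\sigma_\beta\mu(y).$

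We use the following standard facts (see \cite{FK}). First,
\begin{equation}\label{subadd}
d_{x+y}(\lambda+\lambda')\leq d_x(\lambda)+d_y(\lambda'),\quad\lambda,\lambda'\geq0.
\end{equation}
Multiplication by contractions does not increase $d_x.$ If $x=x^*\leq y$ and $y\geq0,$ then $\tau(\chi_{(\lambda,\infty)}(x))\leq d_y(\lambda).$ For projections of finite trace, $\tau(e\wedge(1-e'))\geq\tau(e)-\tau(e').$

Passing from $\M$ to $\M\bar\otimes L_\infty(0,1)$ changes neither $\tau(1)$ nor singular values. Hence, \emph{we assume that $\M$ is atomless}. We may also replace $x$ with the self-adjoint operator
\begin{equation}\label{selfadj}
\begin{pmatrix}0&x\\x^*&0\end{pmatrix}\in\M\otimes M_2,
\end{equation}
where $M_2$ carries the normalized trace. This map is real linear and preserves $\mu.$

A Banach function space $E$ is symmetric if $g\in E$ and $\mu(f)\leq\mu(g)$ imply $f\in E$ and $\|f\|_E\leq\|g\|_E.$ It is fully symmetric if the same conclusion follows from $f\prec\prec g.$ The space $E(\M,\tau)$ consists of all $x$ with $\mu(x)\in E,$ and $\|x\|_E=\|\mu(x)\|_E.$ We have $\|\sigma_N\|_{E\to E}\leq N$ for $N\in\mathbb{N}$ (on a finite interval, the dilated function is restricted to that interval). A symmetric space with order continuous norm is fully symmetric \cite[Theorem II.4.10]{KPS}.

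The signs $r_1,\dots,r_n$ are the coordinates on $\{-1,1\}^n.$ We regard $\sum r_kx_k$ as a random operator, and $\sum r_k\otimes x_k$ as a single operator affiliated with $L_\infty(\{-1,1\}^n)\otimes\M,$ equipped with the trace $\Ex\otimes\tau.$

We need three known results. The first is from \cite{DDP}.

\begin{thm}\label{ddp} For $x,y\in\M,$ we have $\mu(x)-\mu(y)\prec\prec x-y.$
\end{thm}

The second is the inequality by which Enflo's problem was solved in \cite{IVV}, stated here with a non-optimal constant. Let $D_kF(\varepsilon)=\frac12(F(\varepsilon)-F(\varepsilon')),$ where $\varepsilon'$ is obtained from $\varepsilon$ by changing the $k$-th sign.

\begin{thm}\label{ivv} For every Banach space $X$ and every $F:\{-1,1\}^n\to X,$
$$\Ex\|F-\Ex F\|\leq\pi T_p(X)\Big(\sum_k\Ex\|D_kF\|^p\Big)^{1/p}.$$
\end{thm}

The third is the Khintchine inequality of Lust-Piquard and Pisier \cite{LPP}. For $x_k\in L_1(\M,\tau),$ set
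\begin{equation}\label{rc}
|||(x_k)|||=\inf_{x_k=a_k+b_k}\Big\{\Big\|\Big(\sum_ka_ka_k^*\Big)^{1/2}\Big\|_1+\Big\|\Big(\sum_kb_k^*b_k\Big)^{1/2}\Big\|_1\Big\}.
\end{equation}

\begin{thm}\label{lpp} There is an absolute constant $\kappa$ such that $|||(x_k)|||\leq\kappa\,\Ex\|\sum_kr_kx_k\|_1.$
\end{thm}

\section{Existence of commutative models}

This section gives the many-summand counterpart of \eqref{sz}. Its main results are Theorem \ref{upper} and Theorem \ref{lower}.

\begin{defi} A model of the operators $x_1,\dots,x_n$ is a tuple of nonnegative measurable functions $f_1,\dots,f_n$ on $(0,\tau(1))$ such that $\mu(f_k)\leq\mu(x_k)$ for every $k.$
\end{defi}

Only the joint distribution of the $f_k$ matters. We may therefore build a model on any countable disjoint union of finite measure spaces of total measure at most $\tau(1).$ We use two constructions.

Let $(e_j)$ be a countable family of pairwise orthogonal projections with $0<\tau(e_j)<\infty.$ Let $\Omega_j$ be a space of measure $\tau(e_j).$ On $\Omega_j,$ choose $f_1,\dots,f_n$ to be \emph{independent} with respect to the normalized measure, with laws
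$$\Delta\mapsto\frac{\tau(e_j\chi_\Delta(|x_k|))}{\tau(e_j)}.$$
Since $\sum_je_j\leq1,$ we have $d_{f_k}\leq d_{x_k}$ on the disjoint union of the $\Omega_j.$ We call this \emph{the model associated with} $(e_j).$ For a Borel function $\varphi\geq0,$ the mean value of $\sum_k\varphi(f_k)$ on $\Omega_j$ is
\begin{equation}\label{mean}
\frac1{\tau(e_j)}\tau\Big(e_j\sum_k\varphi(|x_k|)\,e_j\Big).
\end{equation}

Next, suppose that we are given countably many models and positive weights $w_i$ with $\sum w_i\leq1.$ Dilating the $i$-th model by $w_i$ and taking the disjoint union gives another model. We call it the \emph{mixture} with weights $w_i.$

\begin{lem}\label{tall} There is a model $(f_k)$ of $(x_k)$ such that
$$m\{\max_kf_k>H\}\geq\frac12\min\Big\{\tau(1),\sum_kd_{x_k}(H)\Big\},\quad H>0.$$
\end{lem}
\begin{proof} If $\tau(1)=\infty,$ take disjoint copies of the functions $\mu(x_k).$ Otherwise, take the model associated with the single projection $1$ and use the inequality $1-\prod(1-t_k)\geq\frac12\min\{1,\sum t_k\}$ for $t_k\in[0,1].$
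\end{proof}

The next lemma produces one model which serves all levels simultaneously.

\begin{lem}\label{levels} Let $\varphi:[0,\infty)\to[0,1]$ be continuous and nondecreasing, with $\varphi(0)=0.$ Set $B_H=\sum_k\varphi(|x_k|/H).$ There is a model $(f_k)$ of $(x_k)$ such that
$$m\Big\{\sum_k\varphi(f_k/H)\geq1\Big\}\geq\frac1{18}d_{B_H}(2),\quad H\in2^{\mathbb{Z}}.$$
\end{lem}
\begin{proof} By \eqref{subadd} and $\tau$-measurability, $d_{B_H}(2)\to0$ as $H\to\infty.$ Consider those $j\in\mathbb{Z}$ for which $d_{B_H}(2)\geq4^j$ for some $H\in2^{\mathbb{Z}},$ and let $H_j$ be the largest such $H.$ Choose a projection $p_j\leq\chi_{(2,\infty)}(B_{H_j})$ with $\tau(p_j)=4^j$ and set
$$e_j=p_j\wedge\Big(1-\bigvee_{i<j}p_i\Big).$$
These projections are pairwise orthogonal and $\tau(e_j)\geq\frac23\cdot4^j.$ Let $(f_k)$ be the associated model.

On $\Omega_j,$ the function $Y=\sum_k\varphi(f_k/H_j)$ is a sum of independent variables with values in $[0,1].$ By \eqref{mean}, its mean $A$ is at least $2.$ Its variance is at most $A.$ The one-sided Chebyshev inequality gives
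$$\Pb(Y<1)\leq\frac{A}{A+(A-1)^2}\leq\frac23.$$

Now let $H\in2^{\mathbb{Z}}$ and $4^j\leq d_{B_H}(2).$ Then $H\leq H_j,$ so $\sum_k\varphi(f_k/H)\geq1$ on a subset of $\Omega_j$ of measure at least $\frac29\cdot4^j.$ It remains to take the supremum over such $j.$
\end{proof}

\begin{thm}\label{upper} Any positive operators $x_1,\dots,x_n$ have a model $(f_k)$ such that
$$\mu\Big(\sum_kx_k\Big)\leq4\sigma_{20}\mu\Big(\sum_kf_k\Big).$$
\end{thm}
\begin{proof} Let $\varphi(s)=\min\{s,1\}$ and $x=\sum x_k.$ We have $x=HB_H+\sum_k(x_k-H)_+.$ By \eqref{subadd},
$$d_x(2H)\leq\min\Big\{\tau(1),\sum_kd_{x_k}(H)\Big\}+d_{B_H}(2).$$
Let $(f_k)$ be the mixture of the models from Lemma \ref{tall} and Lemma \ref{levels}, with weights $1/10$ and $9/10.$ For $H\in2^{\mathbb{Z}},$ the right hand side above is at most $20\,m\{\sum f_k\geq H\}.$ Choosing $\lambda<H\leq2\lambda,$ we obtain $d_x(4\lambda)\leq20\,d_{\sum f_k}(\lambda).$
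\end{proof}

\begin{thm}\label{lower} Let $\tau(1)<\infty.$ Any positive operators $x_1,\dots,x_n$ have a model $(g_k)$ such that
$$\mu(x_k)\leq\sigma_4\mu(g_k)\quad(1\leq k\leq n),\qquad\mu\Big(\sum_kg_k\Big)\leq12\,\mu\Big(\sum_kx_k\Big).$$
\end{thm}
\begin{proof} Set $x=\sum x_k$ and $e_j=\chi_{(2^{j-1},2^j]}(x),$ $j\in\mathbb{Z}.$ Let $(f_k)$ be the model associated with the nonzero $e_j.$ On $\Omega_j,$ set $g_k=f_k$ where $\sum_lf_l\leq6\cdot2^j,$ and $g_k=0$ elsewhere. Since $\sum_j2^je_j\leq2x,$ the second assertion follows.

Fix $k$ and $\lambda>0.$ Let $P=\chi_{(\lambda,2\lambda]}(x_k)$ and $R=1-\sum_{2^j>\lambda/2}e_j.$ Since $\lambda P\leq x_k\leq x,$ we have
$$\lambda RPR\leq RxR\leq\lambda/2.$$
Thus, $\|PRP\|=\|RPR\|\leq1/2$ and $\tau(RP)\leq\tau(P)/2.$ Consequently,
$$\sum_{2^j>\lambda/2}m\big(\Omega_j\cap\{\lambda<f_k\leq2\lambda\}\big)=\tau((1-R)P)\geq\frac12\tau(P).$$
For these $j,$ we have $2\lambda<4\cdot2^j.$ On $\Omega_j,$ the function $\sum_{l\neq k}f_l$ is independent of $f_k,$ and its mean is at most $2^j$ by \eqref{mean}. It is therefore at most $2\cdot2^j$ with probability at least $1/2.$ It follows that
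$$m\{\lambda<g_k\leq2\lambda\}\geq\frac14\tau(\chi_{(\lambda,2\lambda]}(x_k)).$$
Summing over the levels $\lambda,2\lambda,4\lambda,\dots,$ we obtain $d_{x_k}(\lambda)\leq4d_{g_k}(\lambda).$
\end{proof}

If $E$ is a symmetric quasi-Banach space, then so is $E(\M,\tau)$ \cite{Suk}. Theorem \ref{upper} shows that the exponent of normability is preserved as well. For $r=1,$ the inequality below holds with constant $1$ by \cite{KS}.

\begin{cor}\label{rnorm} Let $0<r\leq1$ and let $E$ be a symmetric quasi-Banach function space on $(0,\infty)$ such that $\|f+g\|_E^r\leq\|f\|_E^r+\|g\|_E^r$ for all $f,g\in E.$ Then
$$\Big\|\sum_{k=1}^nx_k\Big\|_E^r\leq160\sum_{k=1}^n\|x_k\|_E^r,\quad x_k\in E(\M,\tau).$$
In particular, $E(\M,\tau)$ has an equivalent $r$-norm.
\end{cor}
\begin{proof} By \eqref{selfadj}, we may assume that $x_k=x_k^*.$ Since $\pm\sum x_k\leq\sum|x_k|,$ we have $d_{\sum x_k}\leq2d_{\sum|x_k|}.$ Theorem \ref{upper} gives a model with $\mu(\sum x_k)\leq4\sigma_{40}\mu(\sum f_k).$ Now use $\|\sigma_{40}\|^r\leq40.$ The equivalent $r$-norm of $x$ is the infimum of $(\sum\|x_k\|_E^r)^{1/r}$ over all finite decompositions $x=\sum x_k.$
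\end{proof}

\section{Existence of commutative models for Rademacher sums}

In this section, $\tau(1)<\infty.$ We show that a noncommutative Rademacher sum is dominated in distribution by a commutative one. The main result is Theorem \ref{rademacher}.

The letters $u,v$ run over the set $\{1,2,4,8,\dots\}.$ Define
$$\psi_u(s)=\min\{us^2,|s|,1\},\quad s\in\mathbb{R}.$$
These functions control the tails of scalar Rademacher sums. The following lemma is a form of Montgomery-Smith's lower estimate \cite{MS1}.

\begin{lem}\label{scalar} If $a_k\geq0$ and $\sum_k\psi_u(a_k)\geq1,$ then $\Pb(\sum_kr_ka_k\geq1/20)\geq e^{-4u}.$
\end{lem}
\begin{proof} Suppose first that the numbers $a_k>1/u$ have sum at least $1/2.$ Then at most $u$ of them already have sum at least $1/2.$ With probability at least $2^{-u-1},$ their signs are all positive and the remaining sum is nonnegative.

Otherwise, $\sum_{a_k\leq1/u}a_k^2\geq1/(2u).$ Collect these $a_k$ into consecutive groups, closing a group as soon as its sum of squares reaches $1/(4u^2).$ A closed group has sum of squares at most $5/(4u^2),$ so there are at least $(2u-1)/5\geq u/5$ closed groups. Keep $\lceil u/5\rceil$ of them. The Rademacher sum $Y$ over a group is symmetric and satisfies $\Ex Y^4\leq3(\Ex Y^2)^2.$ By the Paley--Zygmund inequality, $\Pb(Y\geq1/(4u))\geq3/32.$ Hence, the whole sum is at least $1/20$ with probability at least $\frac12(3/32)^u\geq e^{-4u}.$
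\end{proof}

For the matching upper estimate, we bound the first Walsh coefficients of an operator valued function. Partition $(0,1]$ into the intervals
$$I_1=(e^{-20},1],\qquad I_u=(e^{-20u},e^{-10u}],\quad u\geq2.$$

\begin{lem}\label{levelone} Let $P\in\M$ be a projection and let $h:\{-1,1\}^n\to\M$ satisfy $\delta P\leq h\leq P$ for some $\delta>0.$ Set $\rho=\Ex h,$ $y_k=\Ex(r_kh)$ and $Q_u=\chi_{I_u}(\rho).$ For all self-adjoint contractions $x_k\in\M,$ we have
$$\sum_k\tau(y_kx_k)\leq20\tau(\rho)+4\sum_u\tau\Big(Q_u\rho\sum_k\psi_u(x_k)\Big).$$
\end{lem}
\begin{proof} The operator $\rho$ is invertible in $P\M P,$ so only finitely many $Q_u$ are nonzero. Let $\mathsf{L}$ and $\mathsf{R}$ be left and right multiplication by $\rho$ on $L_2(P\M P).$ Let $\nu_k$ be the joint spectral measure of $(\mathsf{L},\mathsf{R})$ at the vector $y_k.$ Set $w(a)=u$ for $a\in I_u.$ The function $w$ is nonincreasing and $\log(1/a)\leq20w(a).$

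We first prove that
\begin{equation}\label{weighted}
\sum_k\int\frac{d\nu_k(a,b)}{\min\{w(a),w(b)\}(a+b)}\leq80\tau(\rho).
\end{equation}
Work in $P\M P,$ and set $K=w(\rho)^{-1/2}$ and $\eta(A)=\tau(A\log A).$ Since $KhK\leq K^2$ and the logarithm is operator monotone, we have $\eta(KhK)\leq\tau(KhK\log K^2).$ Hence,
$$\Ex\eta(KhK)-\eta(K^2\rho)\leq\tau(K^2\rho\log\rho^{-1})\leq20\tau(\rho).$$
Let $\ell(a,b)=(\log a-\log b)/(a-b),$ with $\ell(a,a)=1/a.$ Lemma \ref{entropy}, applied to the function $KhK,$ gives
$$\sum_k\int\frac1{w(a)w(b)}\,\ell\Big(\frac a{w(a)},\frac b{w(b)}\Big)\,d\nu_k(a,b)\leq40\tau(\rho).$$
By symmetry, it suffices to show that the integrand is at least $1/(2u(a+b))$ when $u=w(a)\leq v=w(b).$ If $v\leq2u,$ this follows from
$$\ell(a/u,b/v)\geq\frac1{\max\{a/u,b/v\}}\geq\frac u{a+b}.$$
If $v\geq4u,$ then $a>e^{-5v}$ and $b\leq e^{-10v}.$ Thus, $\ell(a/u,b/v)\geq5uv/a$ and the integrand is at least $5/a.$ This proves \eqref{weighted}.

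Let $\Pi_u$ be the spectral projection of $(\mathsf{L},\mathsf{R})$ for the set $\{\min\{w(a),w(b)\}=u\}.$ With $P_v=\sum_{u\geq v}Q_u,$ we have $\sum_{u\geq v}\Pi_uy=P_vyP_v.$ Fix $k,$ write $x=x_k$ and $y=y_k,$ and set $s_u=x\chi_{[0,1/u]}(|x|).$ Then
\begin{equation}\label{split}
\tau(yx)=\sum_u\tau((\Pi_uy)s_u)+\sum_u\tau((\Pi_uy)(x-s_u)),\qquad\psi_u(x)=us_u^2+|x-s_u|.
\end{equation}

Consider the first sum. With $T=\mathsf{L}+\mathsf{R}$ and $W=Ps_uP,$ the Cauchy--Schwarz inequality gives
$$\tau((\Pi_uy)s_u)\leq\frac1{4u}\langle T^{-1}\Pi_uy,\Pi_uy\rangle+u\langle T\Pi_uW,\Pi_uW\rangle.$$
By \eqref{weighted}, the first terms add up, over all $u$ and $k,$ to at most $20\tau(\rho).$ On the set defining $\Pi_u,$ the larger of $a,b$ lies in $I_u.$ So $a+b\leq2(a\chi_{I_u}(a)+b\chi_{I_u}(b))$ there. Therefore, the second term is at most $4u\tau(Q_u\rho W^2)\leq4\tau(Q_u\rho\,us_u^2).$

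For the second sum in \eqref{split}, write $x-s_u=\sum_{2\leq v\leq u}z_v,$ where $z_v=s_{v/2}-s_v.$ The $z_v$ are self-adjoint and have orthogonal supports. Since $-\rho\leq y\leq\rho,$ we have $-P_v\rho\leq P_vyP_v\leq P_v\rho.$ Hence, the second sum equals
$$\sum_{v\geq2}\tau(P_vyP_vz_v)\leq\sum_{v\geq2}\tau(P_v\rho|z_v|)=\sum_u\tau(Q_u\rho|x-s_u|).$$
Adding these estimates and summing over $k$ completes the proof.
\end{proof}

\begin{prop}\label{tail} Let $x_k\in\M$ be self-adjoint. Set $S=\sum_kr_k\otimes x_k$ and $B_u=\sum_k\psi_u(x_k).$ Then
$$d_S(29)\leq\sum_kd_{x_k}(1)+2d_{B_1}(2)+16\sum_{u\geq2}e^{-5u}d_{B_u}(2).$$
\end{prop}
\begin{proof} Let $x_k'=x_k\chi_{[0,1]}(|x_k|),$ $P=\chi_{[0,2]}(B_1)$ and $Z=\sum_kr_k\otimes Px_k'P.$ With $S'=\sum_kr_k\otimes x_k',$ we have $S-Z=(S-S')+(1-P)S'+PS'(1-P).$ By \eqref{subadd},
\begin{equation}\label{remove}
d_S(29)\leq\sum_kd_{x_k}(1)+2d_{B_1}(2)+d_Z(29).
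\end{equation}

Take $h$ as in Lemma \ref{levelone}. Since $\psi_u\leq u\psi_1,$ we have $PB_uP\leq2u.$ Consequently, $\tau((PB_uP-2)_+)\leq2u\,d_{B_u}(2),$ and the left hand side vanishes for $u=1.$ For $u\geq2,$ we have $\|Q_u\rho\|\leq e^{-10u}.$ It follows that
$$\sum_u\tau(Q_u\rho B_u)\leq2\tau(\rho)+\sum_{u\geq2}2ue^{-10u}d_{B_u}(2).$$
Apply Lemma \ref{levelone} to the contractions $x_k'.$ Since $\psi_u(x_k')\leq\psi_u(x_k),$ we obtain
$$\Ex\tau(hZ)\leq28\,\Ex\tau(h)+8\sum_{u\geq2}e^{-5u}d_{B_u}(2).$$
By continuity, this holds whenever $0\leq h\leq P.$ Take $h=\chi_{(29,\infty)}(Z).$ The left hand side is then at least $29\,\Ex\tau(h).$ Since $Z$ and $-Z$ have the same distribution,
$$d_Z(29)=2\,\Ex\tau(h)\leq16\sum_{u\geq2}e^{-5u}d_{B_u}(2).$$
Substituting this into \eqref{remove} gives the assertion.
\end{proof}

\begin{thm}\label{rademacher} There is an absolute constant $C\in\mathbb{N}$ such that any $x_1,\dots,x_n\in\M$ have a model $(f_k)$ with
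$$\mu\Big(\sum_kr_k\otimes x_k\Big)\leq C\sigma_C\mu\Big(\sum_kr_k\otimes f_k\Big).$$
\end{thm}
\begin{proof} By \eqref{selfadj}, we may assume that $x_k=x_k^*.$ For $H\in2^{\mathbb{Z}},$ set
$$A(H)=\min\Big\{\tau(1),\sum_kd_{x_k}(H)\Big\},\qquad D_u(H)=d_{\sum_k\psi_u(x_k/H)}(2).$$
Let $S=\sum r_k\otimes x_k.$ Applying Proposition \ref{tail} to the operators $x_k/H$ and using $d_S\leq\tau(1),$ we obtain
\begin{equation}\label{above}
d_S(29H)\leq A(H)+2e^5\sum_ue^{-5u}D_u(H).
\end{equation}
Take the model from Lemma \ref{tall} with weight $1/4.$ For every $u,$ take the model from Lemma \ref{levels} for $\varphi=\psi_u$ with weight $e^{-u}.$ The weights add up to less than $1.$ Let $(f_k)$ be the mixture.

For nonnegative scalars, $\Pb(|\sum r_ka_k|\geq\max a_k)\geq1/2.$ We use this on the first part of the mixture, and Lemma \ref{scalar} on the other parts. This gives
\begin{equation}\label{below}
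(\Pb\otimes m)\Big\{\Big|\sum_kr_k\otimes f_k\Big|\geq\frac H{20}\Big\}\geq\frac1{16}A(H)+\frac1{18}\sum_ue^{-5u}D_u(H).
\end{equation}
Given $\lambda>0,$ choose $H\in2^{\mathbb{Z}}$ with $20\lambda<H\leq40\lambda.$ By \eqref{above} and \eqref{below},
$$d_S(1160\lambda)\leq36e^5\,d_{\sum r_k\otimes f_k}(\lambda).\qedhere$$
\end{proof}

\section{Rademacher averages dominate square functions}

The estimate for cotype requires a lower Khintchine inequality with an absolute constant. The factorization in the next proof, and the idea of testing it on spectral projections, are due to Cadilhac \cite{Cad}. We need the conclusion for the averaged singular value function, so we give the argument in full.

\begin{prop}\label{decomp} Let $\tau(1)<\infty,$ let $x_1,\dots,x_n\in\M$ and set $g=\Ex\mu(\sum_kr_kx_k).$ There is a decomposition $x_k=a_k+b_k$ in $L_1(\M,\tau)$ such that
$$\Big(\sum_ka_ka_k^*\Big)^{1/2}\prec\prec\kappa g,\qquad\Big(\sum_kb_k^*b_k\Big)^{1/2}\prec\prec\kappa g.$$
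\end{prop}
\begin{proof} The infimum in \eqref{rc} is attained. Indeed, regard the rows and columns of a minimizing sequence as functionals on $M_n(\M),$ take a weak$^*$ cluster point, and pass to its normal part. The last operation is contractive, acts entrywise and fixes the $x_k.$

Let $x_k=a_k+b_k$ be an optimal decomposition. Set $\alpha=(\sum a_ka_k^*)^{1/2}$ and $\beta=(\sum b_k^*b_k)^{1/2}.$ By the Hahn--Banach theorem, there are $z_k\in\M$ such that
$$\sum_kz_kz_k^*\leq1,\qquad\sum_kz_k^*z_k\leq1,\qquad\sum_k\tau(x_kz_k^*)=\tau(\alpha)+\tau(\beta).$$
By H\"older's inequality, this forces $\sum\tau(a_kz_k^*)=\tau(\alpha)$ and $\sum\tau(b_kz_k^*)=\tau(\beta).$ Let $U$ be the row $(z_1,\dots,z_n),$ and let $(a_1,\dots,a_n)=\alpha V$ be the polar decomposition. Then
$$0\leq\|\alpha^{1/2}(V-U)\|_2^2=\tau(\alpha UU^*)-\tau(\alpha)\leq0.$$
Hence, $a_k=\alpha z_k$ and $\alpha UU^*=\alpha.$ In the same way, $b_k=z_k\beta$ and $(\sum z_k^*z_k)\beta=\beta.$

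Fix $0<t\leq\tau(1).$ Since $\M$ is atomless, there is a projection $P$ commuting with $\alpha$ such that $\tau(P)=t$ and $\tau(P\alpha)=\int_0^t\mu(\alpha).$ We have
$$\sum_k\tau(Px_kz_k^*)=\tau(P\alpha)+\sum_k\tau(Pz_k\beta z_k^*)\geq\int_0^t\mu(\alpha).$$
By Theorem \ref{lpp}, the left hand side is at most
$$|||(Px_k)|||\leq\kappa\,\Ex\Big\|P\sum_kr_kx_k\Big\|_1\leq\kappa\int_0^tg.$$
Thus, $\alpha\prec\prec\kappa g.$ Taking adjoints gives the estimate for $\beta.$
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first treat function spaces and then deduce the result for sequence spaces.

\begin{proof}[Proof of (i) and (ii) for function spaces] We may assume that $T_p(E),$ respectively $K_q(E),$ is finite. Then $E$ contains no lattice copy of $l_\infty.$ So its norm is order continuous and $E$ is fully symmetric. For $x\in\mathcal{E},$ the operators $x\chi_{(1/j,j]}(|x|)$ converge to $x$ in $\mathcal{E}.$ They are bounded, and their left and right supports have finite trace. Passing to a corner of $\M,$ we may therefore assume that $\tau(1)<\infty$ and $x_1,\dots,x_n\in\M.$ Define
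$$F:\{-1,1\}^n\to E,\quad F(\varepsilon)=\mu\Big(\sum_k\varepsilon_kx_k\Big),\qquad g=\Ex F.$$

(i) Set $\Sigma=(\sum_k\|x_k\|_E^p)^{1/p}.$ By Theorem \ref{ddp}, $\|D_kF(\varepsilon)\|_E\leq\|x_k\|_E.$ Theorem \ref{ivv}, applied in the commutative space $E,$ gives
\begin{equation}\label{deviation}
\Ex\Big\|\sum_kr_kx_k\Big\|_E=\Ex\|F\|_E\leq\|g\|_E+\pi T_p(E)\Sigma.
\end{equation}
Let $S=\sum r_k\otimes x_k.$ The formula $\int_0^t\mu(x)=\inf_{\lambda\geq0}\{t\lambda+\tau((|x|-\lambda)_+)\}$ shows, on averaging over the signs, that $g\prec\prec S.$ For the model $(f_k)$ from Theorem \ref{rademacher}, we therefore have
$$\|g\|_E\leq\|\mu(S)\|_E\leq C^2\Big\|\mu\Big(\sum_kr_k\otimes f_k\Big)\Big\|_E.$$
Identify the measure space $\{-1,1\}^n\times(0,\tau(1))$ with $(0,\tau(1)).$ The functions $\xi_k=r_k\otimes f_k$ become elements of $E$ with $\|\xi_k\|_E\leq\|x_k\|_E.$ The distribution of $\sum\varepsilon_k\xi_k$ does not depend on the signs $\varepsilon_k.$ Hence, $\|\sum\xi_k\|_E\leq T_p(E)\Sigma.$ Together with \eqref{deviation}, this yields
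$$\Ex\Big\|\sum_kr_kx_k\Big\|_E\leq(C^2+\pi)T_p(E)\Sigma.$$
Kahane's inequality replaces the first moment with the second one at the cost of an absolute factor.

(ii) Let $x_k=a_k+b_k$ be as in Proposition \ref{decomp} and set $\alpha=(\sum a_ka_k^*)^{1/2}.$ Then
$$\|\alpha\|_E\leq\kappa\|g\|_E\leq\kappa\,\Ex\|F\|_E.$$
Apply Theorem \ref{lower} to the positive operators $a_ka_k^*,$ and let $h_k$ be the square roots of the resulting functions. We have
$$\mu(a_k)\leq\sigma_4\mu(h_k),\qquad\mu\Big(\Big(\sum_kh_k^2\Big)^{1/2}\Big)\leq\sqrt{12}\,\mu(\alpha).$$
It follows that
$$\Big(\sum_k\|a_k\|_E^q\Big)^{1/q}\leq4\Big(\sum_k\|h_k\|_E^q\Big)^{1/q}\leq4\sqrt{12}\,K_q(E)\|\alpha\|_E\leq14\kappa K_q(E)\,\Ex\|F\|_E.$$
The same argument applies to the operators $b_k^*b_k.$ Therefore, $C_q(\mathcal{E})\leq28\kappa K_q(E).$
\end{proof}

\begin{proof}[Proof of (i)--(iii) for sequence spaces] In (i) and (ii), we may again assume that $E$ has an order continuous norm. Then operators of finite rank are dense in $S_E.$ So it suffices to consider $N\times N$ matrices and a space $E$ of dimension $N.$ Let $\widetilde E$ be the function space on $(0,N)$ given by Lemma \ref{sampling}. The norms of $S_E$ and $\widetilde E(M_N,\mathrm{Tr})$ are equivalent with absolute constants. The constants $T_p$ and $K_q$ of $\widetilde E$ do not exceed those of $E.$ Hence, (i) and (ii) follow from the case already proved.

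The first inequality in (iii) holds because $E$ is the diagonal of $S_E.$ For the second one, let $f_k\in E$ and set $x_k=\mathrm{diag}(f_k)\otimes e_{k1}$ on $l_2\otimes l_2,$ where $e_{k1}$ are matrix units. Then $\|x_k\|_E=\|f_k\|_E$ and, for all signs,
$$\Big\|\sum_k\varepsilon_kx_k\Big\|_E=\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_E.$$
Thus, $K_q(E)\leq C_q(S_E).$
\end{proof}

\section{Appendix}

The first lemma rests on Lieb's convexity theorem \cite{Lieb}. Its scalar case is the entropy proof of Chang's inequality \cite{IMR}.

Let $\tau(1)<\infty.$ For a positive invertible $A\in\M,$ let $\mathsf{L}_A$ and $\mathsf{R}_A$ be left and right multiplication by $A$ on $L_2(\M,\tau).$ For self-adjoint $X\in\M,$ set $\gamma_A(X)=\langle\ell(\mathsf{L}_A,\mathsf{R}_A)X,X\rangle,$ where
\begin{equation}\label{ell}
\ell(a,b)=\frac{\log a-\log b}{a-b}=\int_0^1\frac{ds}{sa+(1-s)b}=\int_0^\infty\frac{dt}{(a+t)(b+t)}.
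\end{equation}
As before, $\eta(A)=\tau(A\log A).$

\begin{lem}\label{entropy} If $h:\{-1,1\}^n\to\M$ takes positive invertible values, then
$$\sum_k\gamma_{\Ex h}(\Ex(r_kh))\leq2\big(\Ex\eta(h)-\eta(\Ex h)\big).$$
\end{lem}
\begin{proof} For a positive invertible operator $T$ on a Hilbert space,
$$\langle T^{-1}X,X\rangle=\sup_Y\{2\Re\langle X,Y\rangle-\langle TY,Y\rangle\}.$$
Taking $T=s\mathsf{L}_A+(1-s)\mathsf{R}_A$ and using the first integral in \eqref{ell}, we see that $\gamma_A(X)$ is jointly convex in $(A,X).$

Suppose that $A\pm X$ are positive and invertible, and set $A_s=A+sX$ for $|s|\leq1.$ The derivative of $\eta(A_s)$ is $\tau(X(1+\log A_s)).$ The derivative of $\log A_s$ is $\int_0^\infty(A_s+t)^{-1}X(A_s+t)^{-1}dt.$ By the second integral in \eqref{ell}, the second derivative of $\eta(A_s)$ is $\gamma_{A_s}(X).$ Taylor's formula and convexity now give
$$\frac{\eta(A+X)+\eta(A-X)}2-\eta(A)=\frac12\int_{-1}^1(1-|s|)\gamma_{A_s}(X)\,ds\geq\frac12\gamma_A(X).$$

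Let $h_k$ be the conditional expectation of $h$ given $r_1,\dots,r_k.$ Then $h_k=h_{k-1}+r_kX_k,$ where $X_k$ depends only on $r_1,\dots,r_{k-1}$ and $\Ex X_k=\Ex(r_kh).$ By the preceding inequality and joint convexity,
$$\Ex\eta(h_k)-\Ex\eta(h_{k-1})\geq\frac12\Ex\gamma_{h_{k-1}}(X_k)\geq\frac12\gamma_{\Ex h}(\Ex(r_kh)).$$
It remains to sum over $k.$
\end{proof}

The second lemma passes from sequence spaces to function spaces. The norm equivalence is a special case of the estimates in \cite{MS2}.

\begin{lem}\label{sampling} Let $E$ be a symmetric sequence space of dimension $N.$ There is a symmetric Banach function space $\widetilde E$ on $(0,N)$ such that $T_p(\widetilde E)\leq T_p(E),$ $K_q(\widetilde E)\leq K_q(E)$ and
$$\frac12\|x\|_E\leq\|x\|_{\widetilde E}\leq6\|x\|_E,\quad x\in M_N.$$
\end{lem}
\begin{proof} Let $U_1,\dots,U_N$ be independent and uniformly distributed on $(0,N).$ The formula
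$$\|f\|_{\widetilde E}=\big(\Ex\|(f(U_1),\dots,f(U_N))\|_E^2\big)^{1/2}$$
defines an equivalent symmetric norm on $L_2(0,N).$ It identifies $\widetilde E$ isometrically with a sublattice of the Bochner space $L_2(E).$ Since $p\leq2\leq q,$ the first two assertions follow from Minkowski's inequality.

Let $s=(s_1,\dots,s_N)$ be the singular values of $x$ in decreasing order. For $f=\mu(x),$ the sampled vector is $Y=(s_{J_1},\dots,s_{J_N}),$ where $J_i=\lceil U_i\rceil.$ Each index $j$ occurs among the $J_i$ with probability at least $1/2.$ By symmetry of the norm and Jensen's inequality,
$$\Ex\|Y\|_E\geq\Ex\big\|\big(s_j\chi_{\{J_1,\dots,J_N\}}(j)\big)_j\big\|_E\geq\frac12\|s\|_E.$$

For the upper estimate, let $N_j=\#\{i:J_i\leq j\}$ and $\Lambda=\max_jN_j/j\geq1.$ The $l$-th largest entry of $Y$ is at most $s_{\lceil l/\Lambda\rceil}.$ Hence, $\|Y\|_E\leq\lceil\Lambda\rceil\|s\|_E\leq2\Lambda\|s\|_E.$ The variables $N_j/j,$ taken in the order $j=N,\dots,1,$ form a martingale, and $\Ex N_1^2\leq2.$ Doob's inequality gives $\Ex\Lambda^2\leq8,$ so $(\Ex\|Y\|_E^2)^{1/2}\leq6\|s\|_E.$
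\end{proof}

\end{document}
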